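\documentclass[reqno,11pt]{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,mathtools}
\usepackage{geometry}
\usepackage[colorlinks]{hyperref}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{theoremA}{Theorem A}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclarePairedDelimiter\abs{\lvert}{\rvert}
\newcommand{\R}{\mathbb R}
\newcommand{\Sf}{\mathbb S}
\newcommand{\Mb}{\overline{M}}
\newcommand{\HH}{{\rm H}}
\newcommand{\dd}{{\,\rm d}}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\ric}{Ric}
\DeclareMathOperator{\Sec}{Sec}
\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\theta}{\vartheta}

\title[Static vacuum manifolds and the AdS soliton]{A new P-function in static vacuum manifolds and the uniqueness of the AdS soliton}
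\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a three-dimensional conformally compact static vacuum metric with no horizon and with flat conformal infinity is an AdS soliton of Horowitz-Myers \cite{HM}. In $3+1$ dimensions, this removes both the convexity assumption and the assumption on the mass from the uniqueness theorem of Galloway-Surya-Woolgar \cite{GSW2}. The proof rests on a new P-function, obtained by adding a curvature eigenvalue to a classical one, which is also related to the vector field of Fogagnolo-Pinamonti \cite{FP}. It obeys the maximum principle for any value of the cosmological constant, and it yields a sharp lower bound on the sectional curvature of the optical metric.
\end{abstract}

\maketitle

\section{Introduction}
Deciding whether a static solution of the Einstein equations is determined by its behaviour at infinity is a classical problem in General Relativity, going back to Lichnerowicz \cite{Lic} and Israel \cite{Isr}. In the vacuum and in $3+1$ dimensions, the unknowns are a Riemannian three-manifold $(M,g)$ and a positive function $f$ such that
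\begin{equation}\label{static}
f\ric-\nabla\nabla f+(\Delta f)g=0,\qquad \Delta f=-\Lambda f,
\end{equation}
where $\Lambda$ is the cosmological constant. The spacetime metric is then $-f^2dt^2+g$. When $\Lambda=-3$, the usual asymptotic condition is that the \emph{optical metric} $\gamma=f^{-2}g$ extends to a closed surface $\Sigma$ at infinity, called the \emph{conformal infinity}.

Let us review what is known about solutions without horizons. If $\Sigma$ is a round sphere, the only one is the anti-de Sitter space, as shown by Boucher-Gibbons-Horowitz \cite{BGH}, Wang \cite{Wan} and Qing \cite{Qin}. If $\Sigma$ is a flat torus, the model is the \emph{AdS soliton}
\begin{equation}\label{soliton}
g=\frac{dr^2}{r^2-r_0^3/r}+\Big(r^2-\frac{r_0^3}{r}\Big)dy^2+r^2dx^2,\qquad f=r,\qquad r\geq r_0>0,
\end{equation}
where $y$ has period $4\pi/(3r_0)$ and the $x$-direction is compactified. It has negative mass, and Horowitz and Myers \cite{HM} proposed it as the ground state for these asymptotics. This raised two questions: whether the soliton minimizes the mass, and whether the solitons are the only static solutions without horizons. The first one was answered by Brendle and Hung \cite{BH1,BH2}. Their result does not decide the second one, since a static metric is a critical point of the mass and need not be a minimizer.

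The closest result to ours is due to Galloway, Surya and Woolgar \cite{GSW1,GSW2}, whose work also covers higher dimensions. They proved the uniqueness of the soliton assuming that the mass is negative and that, near infinity, the level sets of $f$ have semidefinite second fundamental form in the optical metric. These hypotheses make the level sets convex, and allow them to apply a splitting theorem. Observe that one principal curvature vanishes identically on the soliton, so that convexity is not even an open condition there. A different approach to static uniqueness, based on extending the isometries of $\Sigma$ to the interior, was followed in \cite{And,ACD}. However, as pointed out by Harvie and Wang \cite{HW}, sufficient conditions for the results of \cite{And} that it requires are not known. For solutions with horizons we refer to \cite{CS,HW}. In particular, the toroidal Kottler black holes are characterized in \cite{HW}.

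\medskip

\emph{In this paper we prove the static uniqueness of the AdS soliton in $3+1$ dimensions with no assumption on convexity, mass, symmetry or topology.}

\smallskip

We follow the P-function method of Weinberger \cite{Wei}. One term of our P-function is related to the vector field $X$ with nonnegative divergence that Fogagnolo and Pinamonti \cite{FP} introduced on substatic manifolds (see also the integral formula of Li-Xia \cite{LX}). The field $X$ is built from a solution of $\Delta u=-1+(\Delta f/f)u$. Under \eqref{static} with $\Lambda\neq0$ the constant $u=-1/\Lambda$ is such a solution, and $X$ becomes a multiple of $\nabla P_0/f$, where
\begin{equation}\label{P0-intro}
P_0=\abs{\nabla f}^2+\frac{\Lambda}{3}f^2,\qquad \dive\Big(\frac{\nabla P_0}{f}\Big)=2f\abs{S}^2,
\end{equation}
and $S$ is the traceless Ricci tensor of $g$. This special case goes back to \cite{BGH}. It is suited to metrics of constant curvature, and it cannot single out the soliton, where $S$ never vanishes. Our main observation is that the corrected function
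\begin{equation}\label{P-intro}
P=\abs{\nabla f}^2+\frac{\Lambda}{3}f^2+2f^2\lambda_{\max}(S),
\end{equation}
where $\lambda_{\max}$ is the largest eigenvalue with respect to $g$, vanishes identically on the soliton and \emph{still satisfies the maximum principle}. The Laplacian of the new term has no sign. When the right hand side of \eqref{P0-intro} is added to it, however, what remains up to a drift is a product of two eigenvalue gaps, see Proposition \ref{P-prop}.

The function $-P$ is the least sectional curvature of $\gamma$. For a solution without horizons and with arbitrary conformal infinity, of Gauss curvature $K_\Sigma$, we thus get
\begin{equation}\label{sec-intro}
\Sec_\gamma\geq\min_\Sigma K_\Sigma .
\end{equation}
The corresponding bound for the \emph{scalar} curvature of $\gamma$ follows from \eqref{P0-intro}, and was found by Hickling and Wiseman \cite{HiW}. A version of \eqref{sec-intro} that allows for horizons and for either sign of $\Lambda$ is given in Theorem \ref{curvature-th}. When $\Sigma$ is flat, \eqref{sec-intro} implies that $1/f$ is concave in the optical metric. Hence the convexity needed in \cite{GSW2} always holds, and this leads to our main result, Theorem \ref{main-th}: \emph{every conformally compact static vacuum metric with flat conformal infinity is an AdS soliton}. A given flat torus is thus filled by exactly one solution for each choice of the simple closed curve, up to homotopy and orientation, that becomes contractible.

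The use of a curvature eigenvalue is inspired by the maximum principle of Hamilton \cite{Ham}, and by the fact that three-dimensional steady and shrinking Ricci solitons have nonnegative sectional curvature \cite{Ive,Che}. As in those results, it is essential that the Ricci tensor determines the whole curvature, and we make no claim in higher dimensions. To our knowledge, neither the maximum principle for \eqref{P-intro} nor the bound \eqref{sec-intro} has been observed before.

\bigskip

The paper is organized as follows. Section \ref{sec2} contains the definitions, the static equations in the optical metric and the differential inequality for $P$. In Section \ref{sec3} we deduce the curvature estimate and the uniqueness theorem, and in Subsection \ref{subsec} we treat complete manifolds where only one end is known to be conformally compact. The Appendix extends the uniqueness theorem to strictly stationary spacetimes.

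\section{A P-function in static vacuum manifolds}\label{sec2}
We begin by fixing the class of solutions. \emph{The manifold $M$ is always connected and three-dimensional}, and it is not assumed to be orientable.

\begin{definition}[Static vacuum triples]\label{static-def}
A \emph{static vacuum triple} $(M,g,f)$ with cosmological constant $\Lambda\in\R$ consists of a smooth Riemannian three-manifold without boundary and of a positive function $f\in C^\infty(M)$ satisfying \eqref{static}. We set
\[
\phi=\frac1f,\qquad \gamma=\phi^2g,
\]
and we call $\gamma$ the \emph{optical metric}.
\end{definition}

Tracing \eqref{static} shows that $g$ has scalar curvature $2\Lambda$. Therefore
\begin{equation}\label{hess-f}
S=\ric-\frac{2\Lambda}{3}g,\qquad \nabla\nabla f=f\Big(S-\frac{\Lambda}{3}g\Big).
\end{equation}

\begin{definition}[Horizons and conformal infinity]\label{compact-def}
A static vacuum triple is \emph{compactifiable} if $M$ is the interior of a smooth compact manifold $\Mb$ with nonempty boundary $\partial\Mb=N\sqcup\Sigma$, where $N$ and $\Sigma$ are possibly empty unions of connected components with the following properties.
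\begin{itemize}
\item[(i)] The metric $g$ and the function $f$ extend smoothly to $N$, and $f=0$ there. We call $N$ the \emph{horizon}.
\item[(ii)] The metric $\gamma$ extends to $\Sigma$ as a $C^2$ Riemannian metric, and $\phi$ extends as a $C^2$ function with $\phi=0$ and $d\phi\neq0$ on $\Sigma$. The surface $\Sigma$, with the metric induced by $\gamma$, is the \emph{conformal infinity}, and $K_\Sigma$ is its Gauss curvature.
\end{itemize}
If $N=\emptyset$, the triple is called \emph{conformally compact}.
\end{definition}

By \eqref{hess-f} the Hessian of $f$ vanishes on $N$, so that the \emph{surface gravity} $\kappa=\abs{\nabla f}$ is constant on each component of $N$. We do not require $\Sigma$ to be connected, and the regularity in (ii) is lower than the one normally used to define the mass.

\begin{definition}[AdS solitons]\label{soliton-def}
For $r_0>0$, regard \eqref{soliton} as a smooth triple on $\R^2\times\R$, where $r=r_0$ is the origin of $\R^2$ and $3r_0y/2$ is the polar angle. An \emph{AdS soliton} is its quotient by the group generated by an isometry
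\begin{equation}\label{deck}
(r,y,x)\mapsto(r,\pm y+b,x+a),\qquad a>0,\quad b\in\R.
\end{equation}
\end{definition}

These are conformally compact static vacuum triples with $\Lambda=-3$. The conformal infinity carries the flat metric $dx^2+dy^2$. It is a torus or a Klein bottle according to the sign in \eqref{deck}.

\subsection{The optical metric}
The symbols $\nabla$, $\Delta$, $\dive$ and $\abs{\,\cdot\,}$ refer to $g$, while $D$, $\Delta_\gamma$, $\dive_\gamma$, $\abs{\,\cdot\,}_\gamma$ and $\langle\cdot,\cdot\rangle$ refer to $\gamma$. We view $S$ as a symmetric bilinear form, so that it is traceless for both metrics, and we set
\[
P_0=\abs{\nabla f}^2+\frac\Lambda3f^2,\qquad U=fS=\frac{S}{\phi}.
\]
The next identities are essentially known. In particular \eqref{codazzi} is the static form of the conformal invariance of the vacuum Bianchi equations \cite{Pen}. We include the proof, since the exact coefficients matter.

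\begin{proposition}\label{optical-prop}
On any static vacuum triple we have
\begin{gather}
\ric_\gamma=2S-2P_0\gamma,\qquad DD\phi=-\frac\phi2\ric_\gamma,\qquad \abs{D\phi}_\gamma^2=-\frac\Lambda3+P_0\phi^2,\label{optical}\\
dP_0=-2U(D\phi,\cdot),\qquad \Delta_\gamma P_0=2\phi^2\abs{U}_\gamma^2.\label{P0}
\end{gather}
Moreover, $U$ is a Codazzi tensor for $\gamma$, that is
\begin{equation}\label{codazzi}
D_iU_{jk}=D_jU_{ik}.
\end{equation}
\end{proposition}

\begin{proof}
The formulas for the conformal change $\gamma=f^{-2}g$ in dimension three give
\begin{equation}\label{conformal}
\ric_\gamma=\ric+\frac{\nabla\nabla f}{f}+\Big(\frac{\Delta f}{f}-2\frac{\abs{\nabla f}^2}{f^2}\Big)g,\qquad
DD\phi=-\frac{\nabla\nabla f}{f^2}+\frac{\abs{\nabla f}^2}{f^3}g,
\end{equation}
and $D\phi=-\nabla f$ as vector fields. Inserting \eqref{hess-f} we get \eqref{optical}, as well as $dP_0=2fS(\nabla f,\cdot)$, which is the first identity in \eqref{P0}. Since $g$ has constant scalar curvature, $\dive S=0$. Using \eqref{hess-f} again, we find
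\[
\dive\Big(\frac{\nabla P_0}{f}\Big)=2\dive\big(S(\nabla f,\cdot)\big)=2f\abs{S}^2 .
\]
The second identity in \eqref{P0} follows, because $\Delta_\gamma v=f^3\dive(f^{-1}\nabla v)$ for every function $v$, and $f^4\abs{S}^2=\abs{S}^2_\gamma=\phi^2\abs{U}_\gamma^2$.

To prove \eqref{codazzi} we work in a $\gamma$-orthonormal frame, with the convention $(D_iD_j-D_jD_i)\alpha_k=R_{ijkl}\alpha_l$ for one-forms $\alpha$, so that $R_{ijij}$ is a sectional curvature. In dimension three
\[
R_{ijkl}=B_{ik}\gamma_{jl}+B_{jl}\gamma_{ik}-B_{il}\gamma_{jk}-B_{jk}\gamma_{il},
\]
where the Schouten tensor is $B=2\phi U-\frac12P_0\gamma$ by \eqref{optical}. By the first identity in \eqref{P0}, this gives
\[
R_{ijkl}\phi_l=2\phi(\phi_jU_{ik}-\phi_iU_{jk})+D_i(\phi P_0)\gamma_{jk}-D_j(\phi P_0)\gamma_{ik}.
\]
On the other hand, differentiating $D_j\phi_k=-\phi^2U_{jk}+\phi P_0\gamma_{jk}$ we obtain
\[
\begin{split}
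(D_iD_j-D_jD_i)\phi_k={}&-\phi^2(D_iU_{jk}-D_jU_{ik})\\
&+2\phi(\phi_jU_{ik}-\phi_iU_{jk})+D_i(\phi P_0)\gamma_{jk}-D_j(\phi P_0)\gamma_{ik}.
\end{split}
\]
Comparing the two expressions yields \eqref{codazzi}.
\end{proof}

By \eqref{optical} the scalar curvature of $\gamma$ is $-6P_0$. Hence, for any $\gamma$-unit vector $e$, the sectional curvature of the plane orthogonal to $e$ is
\begin{equation}\label{sec}
\Sec_\gamma(e^\perp)=-3P_0-\ric_\gamma(e,e)=-P_0-2\phi\,U(e,e).
\end{equation}
We now check that at infinity all these curvatures agree.

\begin{proposition}\label{infinity-prop}
Let $\Sigma$ be as in Definition \ref{compact-def}, \emph{(ii)}. Then the function $P_0$ and the tensor $S$ extend continuously to $\Sigma$, where $S=0$ and $P_0=-K_\Sigma$.
\end{proposition}

\begin{proof}
The curvature of $\gamma$ is continuous up to $\Sigma$, and by \eqref{optical} so are $P_0$ and $S$. Fix $p\in\Sigma$ and coordinates centred at $p$ in which $M=\{x_3>0\}$. The Christoffel symbols of $\gamma$ are bounded, and thus \eqref{codazzi} gives
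\[
\partial_3\Big(\frac{S_{jk}}{\phi}\Big)-\partial_j\Big(\frac{S_{3k}}{\phi}\Big)=O\Big(\frac1\phi\Big),\qquad j\in\{1,2\},\quad k\in\{1,2,3\}.
\]
The rescaled functions $S_{jk}(\epsilon x)$ and $\phi(\epsilon x)/\epsilon$ satisfy the same relation with right hand side $O(\epsilon/x_3)$. As $\epsilon\to0^+$ they converge locally uniformly to $S_{jk}(p)$ and to $cx_3$, with $c>0$. Passing to the limit in the sense of distributions on $\{x_3>0\}$, we get $S_{jk}(p)/x_3^2=0$ for $j\in\{1,2\}$. So $S(p)$ is a multiple of $dx_3\otimes dx_3$, and being traceless it vanishes.

By \eqref{optical} we have $DD\phi=0$ on $\Sigma$, which is therefore totally geodesic. The Gauss equation and \eqref{sec} now give $K_\Sigma=-P_0$.
\end{proof}

\subsection{The function P and its differential inequality}
Let $u_1\leq u_2\leq u_3$ be the eigenvalues of $U$ with respect to $\gamma$. They are $f^3$ times the eigenvalues of $S$ with respect to $g$, so that the function in \eqref{P-intro} is
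\begin{equation}\label{P-def}
P=P_0+2\phi u_3 .
\end{equation}
By \eqref{sec}, $-P(p)$ is the least sectional curvature of $\gamma$ at $p$.

The function $P$ is continuous, but it may fail to be smooth where $u_2=u_3$. We therefore work with lower barriers, obtained by extending an eigenvector to a unit vector field. The usual choice would be an extension that is parallel at the given point. We let it rotate instead, at a rate prescribed by $D\log\phi$, and the Codazzi equation turns the resulting terms into a drift.

\begin{proposition}\label{P-prop}
Let $(M,g,f)$ be a static vacuum triple and let $p\in M$. There exist a smooth function $\psi$ near $p$, with $\psi\leq P$ and $\psi(p)=P(p)$, and a vector $Y\in T_pM$, with $\abs{Y}_\gamma=2\abs{D\log\phi}_\gamma(p)$, such that at the point $p$
\begin{equation}\label{key}
\Delta_\gamma\psi+\langle Y,D\psi\rangle=4\phi^2(u_3-u_1)(u_3-u_2)\geq0 .
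\end{equation}
\end{proposition}

\begin{proof}
Let $e_1,e_2,e_3$ be a $\gamma$-orthonormal basis of $T_pM$ that diagonalizes $U$, with eigenvalues $u_1,u_2,u_3$, and let $\ell_i=D_i\log\phi(p)$. Choose a smooth $\gamma$-unit vector field $e$ near $p$ such that, at $p$,
\begin{equation}\label{e}
e=e_3,\qquad D_1e=D_2e=0,\qquad D_3e=-\ell_1e_1-\ell_2e_2 .
\end{equation}
Since the prescribed derivatives are orthogonal to $e_3$, it suffices to normalize any vector field satisfying \eqref{e}. We set
\[
w=U(e,e),\qquad\psi=P_0+2\phi w .
\]
Then $\psi\leq P$, with equality at $p$. All the computations that follow are at $p$.

As $U(D_ie,e_3)=0$, we have $w_i=D_iU_{33}$. The first identity in \eqref{P0} reads $D_iP_0=-2\phi u_i\ell_i$, with no summation, and so
\begin{equation}\label{Dpsi}
\psi_i=2\phi\big[w_i+(u_3-u_i)\ell_i\big],\qquad i=1,2,3.
\end{equation}

Next we compute $\Delta_\gamma w$. The tensor $U$ is traceless and Codazzi, hence divergence free. Commuting derivatives as in the identity of Simons \cite{Sim}, we get
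\[
(\Delta_\gamma U)_{33}=\sum_{i}(D_iD_3-D_3D_i)U_{i3}=R_{1313}(u_3-u_1)+R_{2323}(u_3-u_2).
\]
By \eqref{sec}, $R_{1313}=-P_0-2\phi u_2$ and $R_{2323}=-P_0-2\phi u_1$. Since $u_1+u_2=-u_3$, it follows that
\begin{equation}\label{simons}
(\Delta_\gamma U)_{33}=-3P_0u_3+2\phi(u_3^2+2u_1u_2).
\end{equation}
The Leibniz rule gives
\[
\Delta_\gamma w=(\Delta_\gamma U)_{33}+4\sum_i(D_iU)(D_ie,e)+2\sum_iU(D_ie,D_ie)+2U(\Delta_\gamma e,e).
\]
By \eqref{e} and \eqref{codazzi},
\[
\sum_i(D_iU)(D_ie,e)=-\sum_{j=1}^2\ell_jD_3U_{j3}=-\sum_{j=1}^2\ell_jD_jU_{33}=-\sum_{j=1}^2\ell_jw_j .
\]
Since $e$ has unit length, $U(\Delta_\gamma e,e)=u_3\langle\Delta_\gamma e,e\rangle=-u_3(\ell_1^2+\ell_2^2)$. Therefore
\begin{equation}\label{lapw}
\Delta_\gamma w=(\Delta_\gamma U)_{33}-4\sum_{j=1}^2\ell_jw_j-2\sum_{j=1}^2(u_3-u_j)\ell_j^2 .
\end{equation}

Finally, $\Delta_\gamma\phi=3P_0\phi$ by \eqref{optical}, and so the second identity in \eqref{P0} gives
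\[
\Delta_\gamma\psi=2\phi^2\abs{U}_\gamma^2+6P_0\phi u_3+4\phi\sum_{i=1}^3\ell_iw_i+2\phi\,\Delta_\gamma w .
\]
When we insert \eqref{simons} and \eqref{lapw}, the terms containing $P_0$ cancel and we are left with
\begin{equation}\label{lappsi}
\Delta_\gamma\psi=2\phi^2\abs{U}^2_\gamma+4\phi^2(u_3^2+2u_1u_2)-4\phi\sum_{j=1}^2\ell_j\big[w_j+(u_3-u_j)\ell_j\big]+4\phi\,\ell_3w_3 .
\end{equation}
Since $\abs{U}_\gamma^2=2u_3^2-2u_1u_2$, the first two terms add up to
\[
4\phi^2(2u_3^2+u_1u_2)=4\phi^2(u_3-u_1)(u_3-u_2).
\]
By \eqref{Dpsi}, the remaining ones equal $-2\ell_1\psi_1-2\ell_2\psi_2+2\ell_3\psi_3$. This proves \eqref{key} with $Y=2(\ell_1e_1+\ell_2e_2-\ell_3e_3)$.
\end{proof}

\begin{remark}[Relation between $P$ and the vector field of \cite{FP}]\label{XP}
For $\Lambda\neq0$ and $u=-1/\Lambda$, the vector field of \cite[Proposition 2.4]{FP} and its divergence are
\[
X=\frac{1}{\Lambda^2}\frac{\nabla P_0}{f},\qquad \dive X=\frac{2}{\Lambda^2}f\abs{S}^2 .
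\]
Thus the term $2\phi^2\abs{U}_\gamma^2$ in \eqref{lappsi} is $\Lambda^2f^3\dive X$. On the soliton \eqref{soliton} one finds $P_0=-r_0^3/r$ and $(u_1,u_2,u_3)=r_0^3\,(-1,\frac12,\frac12)$. Hence $P\equiv0$, and the positive contribution of $\dive X$ cancels exactly the second term in \eqref{lappsi}, which is negative.
\end{remark}

\section{Curvature estimates and geometric consequences}\label{sec3}
We now combine Proposition \ref{P-prop} with the boundary values of $P$. The resulting estimate is the main step towards Theorem \ref{main-th}.

\begin{theorem}[Main curvature estimate]\label{curvature-th}
Let $(M,g,f)$ be a compactifiable static vacuum triple with horizon $N$ and conformal infinity $\Sigma$. Then on $M$ we have
\begin{equation}\label{curvature-f}
\Sec_\gamma\geq-P\geq\min\Big\{\min_\Sigma K_\Sigma,\ -\max_N\kappa^2\Big\},
\end{equation}
where an entry is omitted if the corresponding set is empty. If the second inequality is an equality at some point of $M$, then $P$ is constant.
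\end{theorem}

\begin{proof}
The function $P$ extends continuously to $\Mb$. It equals $\kappa^2$ on $N$ by \eqref{P-intro}, and it equals $-K_\Sigma$ on $\Sigma$ by Proposition \ref{infinity-prop}, since $\phi u_3$ is the largest eigenvalue of $S$ with respect to $\gamma$. It is then enough to show that $P$ is constant if it attains $m=\max_{\Mb}P$ in $M$. This is the strong maximum principle for barriers of Calabi \cite{Cal}. We recall the argument, because our drift depends on the barrier.

Suppose that $\{P=m\}\cap M$ is neither empty nor the whole of $M$. Then there is a closed coordinate ball $B\subset M$, with centre $x_0$ and radius $\rho$, that meets $\{P=m\}$ at a single point $q\in\partial B$. Let $B'$ be a small closed coordinate ball centred at $q$ and not containing $x_0$, and let $C=\max_{B'}2\abs{D\log\phi}_\gamma$. For large $\alpha$, the function
\[
h(x)=e^{-\alpha\abs{x-x_0}^2}-e^{-\alpha\rho^2},
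\]
defined through the Euclidean norm of the chart, satisfies $\Delta_\gamma h>C\abs{Dh}_\gamma$ on $B'$. On $\partial B'\setminus B$ we have $h<0$, and on the compact set $\partial B'\cap B$ we have $P<m$. So for small $\epsilon>0$ the function $P+\epsilon h$ is smaller than $m$ on $\partial B'$. As it equals $m$ at $q$, it attains its maximum over $B'$ at an interior point $p$.

Let $\psi$ be the barrier at $p$ given by Proposition \ref{P-prop}. Then $\psi+\epsilon h$ has a local maximum at $p$, where consequently $D\psi=-\epsilon Dh$ and
\[
\Delta_\gamma\psi\leq-\epsilon\Delta_\gamma h<-C\abs{D\psi}_\gamma .
\]
This contradicts \eqref{key}.
\end{proof}

\begin{remark}[Positive cosmological constant]
If $\Lambda=3$, then $\Sigma=\emptyset$ by the last identity in \eqref{optical}, and \eqref{curvature-f} reads
\[
\abs{\nabla f}^2+f^2+2f^2\lambda_{\max}(S)\leq\max_N\kappa^2 .
\]
Equality holds everywhere on the de Sitter and on the Nariai solutions. Without the last term on the left, this is a known gradient estimate, see e.g.\ \cite{BM}. Since $\abs{S}\leq\sqrt6\,\lambda_{\max}(S)$, the deficit in that estimate bounds $f^2\abs{S}$ pointwise.
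\end{remark}

In the absence of horizons, a sign on $K_\Sigma$ gives the convexity of all the level sets of $f$.

\begin{proposition}\label{convex-prop}
Let $(M,g,f)$ be a conformally compact static vacuum triple with $K_\Sigma\geq0$. Then on $M$
\begin{equation}\label{convex-f}
\Sec_\gamma\geq0,\qquad DD\phi\leq0,\qquad \nabla\nabla f\geq\frac{\abs{\nabla f}^2}{f}\,g .
\end{equation}
Unless $\Sigma$ is flat, the three inequalities are strict.
\end{proposition}

\begin{proof}
Theorem \ref{curvature-th} gives $P\leq0$. If $P$ vanishes at a point of $M$, then it vanishes identically and $K_\Sigma\equiv0$. This proves the claims on $\Sec_\gamma$. The others follow from \eqref{optical} and \eqref{conformal}.
\end{proof}

We can now prove the main result. Once convexity is known, one could continue along the lines of \cite{GSW2}. Having a sign on the curvature as well, we use the Bochner technique instead, which needs no further regularity at infinity.

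\begin{theorem}[Uniqueness of the AdS soliton]\label{main-th}
Let $(M,g,f)$ be a conformally compact static vacuum triple with $\Lambda=-3$ and with flat conformal infinity $\Sigma$. Then $(M,g,f)$ is isometric to an AdS soliton.

In particular, $\Sigma$ is connected. If it is a torus $\R^2/\Gamma$, then $\Mb$ is a solid torus, and the triple is determined by the primitive vector $\pm v\in\Gamma$ that is contractible in $\Mb$, with $r_0=4\pi/(3\abs{v})$. Every primitive vector occurs.
\end{theorem}

\begin{proof}
We divide the proof into three steps.

\smallskip

\emph{Step 1: the optical metric has a parallel vector field.}
For small $\epsilon>0$, the set $M_\epsilon=\{\phi\geq\epsilon\}$ is a smooth compact manifold homeomorphic to $\Mb$. By the Gauss-Bonnet Theorem $\chi(\Mb)=\chi(\Sigma)/2=0$. Since the Betti numbers satisfy $b_0=1$ and $b_3=0$, we get $b_1\geq1$. By Hodge theory with absolute boundary conditions \cite{Sch}, each class in $H^1(M_\epsilon;\R)$ contains a smooth one-form that is closed, coclosed for $\gamma$, and has vanishing normal component on $\partial M_\epsilon$. Let $\xi\not\equiv0$ be the vector field dual to such a form. The Bochner identity gives
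\[
\dive_\gamma(D_\xi\xi)=\abs{D\xi}_\gamma^2+\ric_\gamma(\xi,\xi).
\]
The outer unit normal of $M_\epsilon$ is $-D\phi/\abs{D\phi}_\gamma$. As $\xi$ is tangent to the boundary, we have there $-\langle D_\xi\xi,D\phi\rangle=DD\phi(\xi,\xi)$. The Divergence Theorem yields
\[
\int_{M_\epsilon}\abs{D\xi}_\gamma^2+\ric_\gamma(\xi,\xi)\dd\mu_\gamma=\int_{\partial M_\epsilon}\frac{DD\phi(\xi,\xi)}{\abs{D\phi}_\gamma}\dd\sigma_\gamma ,
\]
and \eqref{convex-f} forces $D\xi=0$.

The space of parallel vector fields on $M_\epsilon$ has thus dimension between $1$ and $3$, and restriction to a smaller $M_{\epsilon'}$ is injective. The dimension is then constant for small $\epsilon$, and the restrictions are isomorphisms. Hence there is a parallel $\gamma$-unit vector field $\xi$ on the whole of $M$. We denote by $\eta$ its dual one-form.

\smallskip

\emph{Step 2: the equations for $\phi$.}
Since $\xi$ is parallel, the planes containing it have zero curvature. As the scalar curvature of $\gamma$ is $-6P_0$, we get from \eqref{optical}
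\[
\ric_\gamma=-3P_0(\gamma-\eta\otimes\eta),\qquad 2S=-P_0(\gamma-3\eta\otimes\eta).
\]
In particular $DD\phi(\xi,\cdot)=0$, so that $\langle\xi,D\phi\rangle$ is constant. It vanishes at a maximum point of $\phi$, and hence everywhere. The first identity in \eqref{P0} becomes $dP_0=P_0\,d\phi/\phi$, that is, $P_0/\phi$ is constant. Evaluating the last identity in \eqref{optical} at a maximum point of $\phi$ shows that this constant is negative, and we call it $-r_0^3$. Therefore
\begin{equation}\label{ode}
\abs{D\phi}_\gamma^2=1-r_0^3\phi^3,\qquad DD\phi=-\frac32r_0^3\phi^2(\gamma-\eta\otimes\eta).
\end{equation}

\smallskip

\emph{Step 3: integration.}
The critical set of $\phi$ is the compact set $\mathcal C=\{\phi=1/r_0\}$. Near any of its points, $\gamma$ is the product of a surface and of an interval tangent to $\xi$, and by \eqref{ode} $\phi$ is a function on the surface with a nondegenerate maximum. So $\mathcal C$ is a finite union of closed orbits of $\xi$. Every trajectory of $D\phi$ approaches one of them, and their basins of attraction are open and disjoint. Since $M$ is connected, $\mathcal C$ is a single closed geodesic, say of length $a$.

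Let $\Phi$ solve $\Phi''=-\frac32r_0^3\Phi^2$ with $\Phi(0)=1/r_0$ and $\Phi'(0)=0$, and let $L$ be its first positive zero. Then $(\Phi')^2=1-r_0^3\Phi^3$, and $\Phi$ is strictly decreasing on $[0,L]$. The function $s=\Phi^{-1}\circ\phi$ is continuous on $M$ and smooth on $M\setminus\mathcal C$, where \eqref{ode} gives
\begin{equation}\label{s}
\abs{Ds}_\gamma=1,\qquad DDs=\frac{\Phi''(s)}{\Phi'(s)}\,(\gamma-\eta\otimes\eta-ds\otimes ds).
\end{equation}
The trajectory of $-Ds$ from any point is a unit speed geodesic orthogonal to $\xi$, and it reaches $\mathcal C$ after time $s$. Conversely, a unit speed geodesic leaving $\mathcal C$ orthogonally stays orthogonal to $\xi$, and by \eqref{ode} the value of $\phi$ along it at time $\tau$ is $\Phi(\tau)$. It is thus defined for $0\leq\tau<L$, and it is a trajectory of $Ds$ for $\tau>0$. It follows that the normal exponential map of $\mathcal C$ is a bijection from the open disc bundle of radius $L$ onto $M$. It is a diffeomorphism near the zero section, and then everywhere by the flow of $Ds$.

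Let $x$ be the arclength along $\mathcal C$, and let $(s,\theta)$ be polar coordinates in the normal planes with respect to a parallel frame. These are coordinates on the universal cover of $M$. The flow of $\xi$ consists of isometries whose differential is the parallel transport, so that $\partial_x=\xi$. The discs $\{x=\mathrm{const}\}$ lie in leaves of the parallel distribution $\xi^\perp$, so that $\partial_s$ and $\partial_\theta$ are orthogonal to $\xi$. They are also orthogonal to each other, because $\partial_s=Ds$. By \eqref{s} we have $\partial_s\log\abs{\partial_\theta}_\gamma=\Phi''/\Phi'$, and $\abs{\partial_\theta}_\gamma/s\to1$ as $s\to0^+$. Hence $\abs{\partial_\theta}_\gamma=\Phi'(s)/\Phi''(0)$, with $\Phi''(0)=-3r_0/2$, and
\[
\gamma=\frac{d\phi^2}{1-r_0^3\phi^3}+\frac{4}{9r_0^2}(1-r_0^3\phi^3)\,d\theta^2+dx^2 .
\]
Setting $r=1/\phi=f$ and $y=2\theta/(3r_0)$, the metric $g=r^2\gamma$ takes the form \eqref{soliton}. The deck group is generated by the translation of length $a$ in $x$ composed with an element of $\mathrm O(2)$, given by the normal holonomy of $\mathcal C$. This is a map of the form \eqref{deck}, and so the triple is an AdS soliton.

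When the sign in \eqref{deck} is positive, $\Sigma$ is the quotient of the $(y,x)$-plane by the lattice generated by $v=(4\pi/(3r_0),0)$ and $(b,a)$, and $v$ generates the kernel of $\pi_1(\Sigma)\to\pi_1(\Mb)$. Conversely, a primitive vector of a lattice can be completed to a basis, which has this form in suitable orthonormal coordinates. The lattice and the vector determine $r_0$ and the deck group, and the last claims follow.
\end{proof}

\subsection{Rigidity with arbitrary further ends}\label{subsec}
It is enough to impose the asymptotic condition on a single end. We say that a static vacuum triple has a \emph{flat conformally compact end} if $M$ contains a closed subset diffeomorphic to $\Sigma\times(0,1]$, with $\Sigma$ a closed connected surface, such that $\gamma$ and $\phi$ extend to $\Sigma\times\{0\}$ as in Definition \ref{compact-def}, (ii), with $K_\Sigma\equiv0$.

We use the following splitting theorem of Cai and Galloway \cite{CG}. Let $W$ be a complete Riemannian manifold of dimension $n+1$ with $\ric\geq-n$, and let $o\in W$. Suppose that there are compact separating hypersurfaces $T_k$ with $d(o,T_k)\to\infty$, whose mean curvatures with respect to the normal pointing away from $o$ satisfy $\HH\geq n-\epsilon_k e^{-2d(o,T_k)}$ with $\epsilon_k\to0$. Then either $W$ has one end, or it is isometric to $(\R\times W_0,d\rho^2+e^{2\rho}g_0)$ with $W_0$ compact.

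\begin{theorem}\label{complete-th}
Let $(M,g,f)$ be a static vacuum triple with $\Lambda=-3$, such that $g$ is complete and at least one end is flat conformally compact. Then the triple is either an AdS soliton or a hyperbolic cusp $(\R\times\Sigma,\,ds^2+e^{2s}g_\Sigma,\,e^s)$ with $g_\Sigma$ flat.
\end{theorem}

\begin{proof}
If $M$ has one end, the triple is conformally compact and Theorem \ref{main-th} applies. Assume that it has more. Then $W=M\times\Sf^1$, with the metric $g+f^2dt^2$, is complete and has more than one end. By \eqref{static} it is Einstein, with constant $-3$.

For large $k$, let $T_k$ be the product with $\Sf^1$ of the level set $\{f=k\}$ in the given end. It is compact and separating. Setting $\nu=\nabla f/\abs{\nabla f}$ and $z=\abs{\nabla f}/f$, by \eqref{hess-f} its mean curvature is
\[
\HH=\frac{\Delta f-\nabla\nabla f(\nu,\nu)}{\abs{\nabla f}}+\frac{\abs{\nabla f}}{f}=\frac{2-S(\nu,\nu)}{z}+z .
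\]
Proposition \ref{infinity-prop}, whose proof is local, gives $z^2=1+P_0\phi^2=1+o(\phi^2)$ and $\abs{S}=\phi^2\abs{S}_\gamma=o(\phi^2)$. Hence $\HH=3+o(k^{-2})$, and following a trajectory of $\nabla f$ we get $d(o,T_k)\leq\log k+C$. Moreover $d(o,T_k)\to\infty$ by completeness. The splitting theorem then applies.

The Einstein equation forces $g_0$ to be Ricci flat, hence flat since $W_0$ is three-dimensional. So $W$ is hyperbolic, and so is its totally geodesic hypersurface $M$. Thus $S\equiv0$, and $P_0\equiv0$ by \eqref{P0} and Proposition \ref{infinity-prop}. The function $s=\log f$ then satisfies $\abs{\nabla s}=1$ and $\nabla\nabla s=g-ds\otimes ds$, and its gradient flow identifies the triple with a cusp.
\end{proof}

\setcounter{equation}{0}
\renewcommand\theequation{A.\arabic{equation}}
\section*{Appendix: strictly stationary spacetimes}
Theorem \ref{main-th} remains true if the timelike Killing field is not assumed to be orthogonal to a family of hypersurfaces. The reduction to the static case is an adaptation of the staticity argument of Lichnerowicz \cite{Lic}.

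\begin{theoremA}
Let $\Mb$ be a compact connected three-manifold with interior $M$ and nonempty boundary $\Sigma$. Let $\gamma$, $A$ and $\phi$ be a Riemannian metric, a one-form and a function, all smooth on $\Mb$, with $\phi>0$ on $M$ and with $\phi=0$, $d\phi\neq0$ on $\Sigma$. Suppose that the Lorentzian metric
\begin{equation}\label{stationary}
\mathbf g=\phi^{-2}\big[-(dt+A)^2+\gamma\big]
\end{equation}
on $\R\times M$ satisfies $\ric_{\mathbf g}=-3\mathbf g$, that $\gamma$ induces a flat metric on $\Sigma$, and that the pull-back of $A$ to $\Sigma$ vanishes. Then, after a change of the time coordinate, $\mathbf g=-f^2dt^2+g$ where $(M,g,f)$ is an AdS soliton.
\end{theoremA}

\begin{proof}
We first show that $dA=0$. For this we may pass to the orientable double cover. Since $\mathbf g$ is Einstein, the traceless Hessian of $\phi$ in the metric $\phi^2\mathbf g$ equals $-\phi/2$ times the traceless Ricci tensor of that metric, and so it vanishes on $\R\times\Sigma$. The field $\partial_t$ is Killing for $\phi^2\mathbf g$, its dual one-form is $-(dt+A)$, and $\partial_t\phi=0$. Hence the Hessian of $\phi$, evaluated on $\partial_t$ and on the orthogonal lift $V-A(V)\partial_t$ of a vector $V\in T\Mb$, equals $\frac12dA(V,D\phi)$. It follows that $dA(\cdot,D\phi)=0$ on $\Sigma$. The pull-back of $dA$ to $\Sigma$ vanishes as well, and thus $\abs{dA}_\gamma=O(\phi)$.

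Up to a sign, the twist form of $\partial_t$ in the metric $\mathbf g$ is $\omega=\phi^{-2}\ast_\gamma dA$. The twist form of a Killing field is closed whenever the field is an eigenvector of the Ricci tensor \cite[Section 7.1]{Wal}. So $d\omega=0$, and Stokes' Theorem gives
\begin{equation}\label{twist}
\int_{\{\phi\geq\epsilon\}}\phi^{-2}\abs{dA}_\gamma^2\dd\mu_\gamma=\int_{\{\phi=\epsilon\}}A\wedge\omega .
\end{equation}
Take a collar of $\Sigma$ in which $\phi$ is the transverse coordinate, and let $i_\tau\colon\Sigma\to\{\phi=\tau\}$ be the corresponding embeddings. Since $i_0^*A=0$, Cartan's formula yields
\[
i_\epsilon^*A=d\int_0^\epsilon i_\tau^*\big(A(\partial_\phi)\big)\dd\tau+\int_0^\epsilon i_\tau^*\big(dA(\partial_\phi,\cdot)\big)\dd\tau .
\]
The exact term does not contribute to \eqref{twist}, because $\omega$ is closed. The other one is $O(\epsilon^2)$, while $\omega=O(1/\epsilon)$. Letting $\epsilon\to0^+$ in \eqref{twist}, we obtain $dA=0$.

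The metric \eqref{stationary} is then locally static, so that $(M,\phi^{-2}\gamma,1/\phi)$ satisfies \eqref{static}. By Theorem \ref{main-th} it is an AdS soliton. In particular $\pi_1(\Sigma)\to\pi_1(\Mb)$ is onto. The closed form $A$ has no periods on $\Sigma$, hence it is exact on $\Mb$, and it can be absorbed into $dt$.
\end{proof}

\begin{thebibliography}{GSW03}

\bibitem[And08]{And} M. T. Anderson, \emph{Einstein metrics with prescribed conformal infinity on 4-manifolds}, Geom. Funct. Anal. 18 (2008), 305--366.

\bibitem[ACD02]{ACD} M. T. Anderson, P. T. Chru\'sciel and E. Delay, \emph{Non-trivial, static, geodesically complete, vacuum space-times with a negative cosmological constant}, J. High Energy Phys. 10 (2002), 063.

\bibitem[BM18]{BM} S. Borghini and L. Mazzieri, \emph{On the mass of static metrics with positive cosmological constant: I}, Classical Quantum Gravity 35 (2018), 125001.

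\bibitem[BGH84]{BGH} W. Boucher, G. W. Gibbons and G. T. Horowitz, \emph{Uniqueness theorem for anti-de Sitter spacetime}, Phys. Rev. D 30 (1984), 2447--2451.

\bibitem[BH24]{BH1} S. Brendle and P.-K. Hung, \emph{Systolic inequalities and the Horowitz-Myers conjecture}, preprint (2024).

\bibitem[BH25]{BH2} S. Brendle and P.-K. Hung, \emph{The rigidity statement in the Horowitz-Myers conjecture}, preprint (2025).

\bibitem[CG99]{CG} M. Cai and G. J. Galloway, \emph{Boundaries of zero scalar curvature in the AdS/CFT correspondence}, Adv. Theor. Math. Phys. 3 (1999), 1769--1783.

\bibitem[Cal58]{Cal} E. Calabi, \emph{An extension of E. Hopf's maximum principle with an application to Riemannian geometry}, Duke Math. J. 25 (1958), 45--56.

\bibitem[Che09]{Che} B.-L. Chen, \emph{Strong uniqueness of the Ricci flow}, J. Differential Geom. 82 (2009), 363--382.

\bibitem[CS01]{CS} P. T. Chru\'sciel and W. Simon, \emph{Towards the classification of static vacuum spacetimes with negative cosmological constant}, J. Math. Phys. 42 (2001), 1779--1817.

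\bibitem[FP22]{FP} M. Fogagnolo and A. Pinamonti, \emph{New integral estimates in substatic Riemannian manifolds and the Alexandrov Theorem}, J. Math. Pures Appl. 163 (2022), 299--317.

\bibitem[GSW02]{GSW1} G. J. Galloway, S. Surya and E. Woolgar, \emph{A uniqueness theorem for the anti-de Sitter soliton}, Phys. Rev. Lett. 88 (2002), 101102.

\bibitem[GSW03]{GSW2} G. J. Galloway, S. Surya and E. Woolgar, \emph{On the geometry and mass of static, asymptotically AdS spacetimes, and the uniqueness of the AdS soliton}, Comm. Math. Phys. 241 (2003), 1--25.

\bibitem[HW25]{HW} B. Harvie and Y.-K. Wang, \emph{On the geometry and uniqueness of asymptotically locally hyperbolic static vacuum black holes}, arXiv:2509.18026 (2025).

\bibitem[HW16]{HiW} A. Hickling and T. Wiseman, \emph{AdS/CFT and the geometry of an energy gap}, Classical Quantum Gravity 33 (2016), 035007.

\bibitem[Ham86]{Ham} R. S. Hamilton, \emph{Four-manifolds with positive curvature operator}, J. Differential Geom. 24 (1986), 153--179.

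\bibitem[HM98]{HM} G. T. Horowitz and R. C. Myers, \emph{AdS-CFT correspondence and a new positive energy conjecture for general relativity}, Phys. Rev. D 59 (1998), 026005.

\bibitem[Isr67]{Isr} W. Israel, \emph{Event horizons in static vacuum space-times}, Phys. Rev. 164 (1967), 1776--1779.

\bibitem[Ive93]{Ive} T. Ivey, \emph{Ricci solitons on compact three-manifolds}, Differential Geom. Appl. 3 (1993), 301--307.

\bibitem[LX19]{LX} J. Li and C. Xia, \emph{An integral formula and its applications on sub-static manifolds}, J. Differential Geom. 113 (2019), 493--518.

\bibitem[Lic55]{Lic} A. Lichnerowicz, \emph{Th\'eories relativistes de la gravitation et de l'\'electromagn\'etisme}, Masson, Paris, 1955.

\bibitem[Pen65]{Pen} R. Penrose, \emph{Zero rest-mass fields including gravitation: asymptotic behaviour}, Proc. Roy. Soc. London Ser. A 284 (1965), 159--203.

\bibitem[Qin04]{Qin} J. Qing, \emph{On the uniqueness of AdS space-time in higher dimensions}, Ann. Henri Poincar\'e 5 (2004), 245--260.

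\bibitem[Sch95]{Sch} G. Schwarz, \emph{Hodge decomposition: a method for solving boundary value problems}, Lecture Notes in Math. 1607, Springer, Berlin, 1995.

\bibitem[Sim68]{Sim} J. Simons, \emph{Minimal varieties in Riemannian manifolds}, Ann. of Math. 88 (1968), 62--105.

\bibitem[Wal84]{Wal} R. M. Wald, \emph{General Relativity}, University of Chicago Press, Chicago, 1984.

\bibitem[Wan05]{Wan} X. Wang, \emph{On the uniqueness of the AdS spacetime}, Acta Math. Sin. (Engl. Ser.) 21 (2005), 917--922.

\bibitem[Wei71]{Wei} H. F. Weinberger, \emph{Remark on the preceding paper of Serrin}, Arch. Rational Mech. Anal. 43 (1971), 319--320.

\end{thebibliography}

\end{document}
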